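# Online makespan minimization below the Fleischer–Wahl bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic online algorithm for makespan minimization on m identical machines that is 1.915-competitive for all sufficiently large m. This is the first improvement on the ratio 1.9201 of Fleischer and Wahl (2000). It also improves the best known randomized ratio, 1.916, and passes the barrier of 1.917 that Albers proved for the standard method of analysis. The proof is self-contained and uses no computer search.

## 1. Introduction

Jobs with positive sizes arrive one at a time. Each must be assigned immediately and irrevocably to one of m identical machines. An algorithm is *c-competitive* if its maximum load is always at most c·OPT, where OPT is the optimal offline makespan.

Epstein, Lassota, Levin, Maack and Rohwedder [4] showed that limiting the number of jobs per machine raises the best possible ratio to at least 2. Their benchmark is the unconstrained problem, whose optimal ratio is one of the oldest open questions in online algorithms. That problem is the subject of this paper.

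**Previous results.** Graham's greedy algorithm has ratio 2 − 1/m [6]. For large m this was improved to 1.986 by Bartal, Fiat, Karloff and Vohra [3], to 1.945 by Karger, Phillips and Torng [9], and to 1.923 by Albers [1]. In 2000, Fleischer and Wahl [5] obtained

$$1+\sqrt{(1+\ln 2)/2}\approx 1.9201 \qquad (m\to\infty).$$

This is still the record; see [8, 11]. The best lower bound is 1.887111, due to Xiao and Tan [11], improving on Rudin's 1.88 [10].

The best randomized ratio for large m is 1.916, due to Albers [2]. She also proved that no deterministic ratio below 1.917 can be established using only the three standard lower bounds on OPT: the average load, the largest job, and twice the (m+1)-st largest job.

**Theorem 1.** *There is a constant m₀ and a deterministic polynomial-time online algorithm that is 1.915-competitive on m identical machines for every m ≥ m₀.*

In particular, the Fleischer–Wahl constant is not the asymptotically optimal ratio. We do not determine the optimal ratio, and we make no claim for small m.

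**Idea.** Scale OPT to 1. The classical analysis is tight in the following situation:

1. All machines have load about 0.42.
2. Jobs of size about 1/2 raise most machines to 0.92.
3. Geometrically growing jobs raise the remaining machines.
4. A job of size 1 arrives.

Our algorithm ensures that such a flat base can only be built from many jobs larger than 1/4. These jobs pack badly with the jobs of size about 1/2. At an *intermediate* time, the optimum is therefore noticeably larger than the standard lower bounds. The algorithm detects this and uses the extra room.

Keeping a fraction of the machines lightly loaded goes back to [3]. Combining geometric growth with a count of m+1 large jobs follows [1, 5]. Our extra bound on OPT is a pairing bound of the kind used in Graham's analysis of LPT [7]. The new ingredients are the two placement rules below and the analysis of how the flat base was built.

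## 2. The algorithm

Fix

$$c=1.915,\quad h=c-1=0.915,\quad b=h-\tfrac12=0.415,\quad K=c/h,$$

$$\kappa=0.345,\quad z=0.08,\quad k=\lceil \kappa m\rceil,\quad Z=\lceil zm\rceil .$$

Let p₍₁₎ ≥ p₍₂₎ ≥ … be the sizes seen so far, including the current job, padded with zeros. Define

$$\Lambda=\max\Big\{\frac1m\sum_i p_{(i)},\ \ p_{(1)},\ \ \max_{1\le j\le m}\min\big\{p_{(j)}+p_{(2m+1-j)},\ 3p_{(2m+1-j)}\big\}\Big\}.$$

This quantity never decreases, and Λ ≤ OPT. To verify the last term, consider the 2m+1−j largest jobs in any schedule. Either one of the j largest shares a machine with another of these jobs, or the remaining 2(m−j)+1 lie on m−j machines, in which case three of them share a machine.

Let ℓ₁ ≤ … ≤ ℓₘ be the loads before the current job is placed. "Machine i" means the machine currently in position i, and its *rank* is i/m. Put

$$\ell(r)=\ell_{\lceil rm\rceil},\qquad A_i=\frac{\ell_{i-k}+\dots+\ell_{i-1}}{k}\quad(i>k).$$

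A job of size p is placed by the first rule that applies.

1. **Stack.** If some i > k satisfies ℓᵢ + p ≤ min{cΛ, K·Aᵢ}, place the job on any such machine.
2. **Lift.** Place the job on machine Z+1 if
$$p/2\le \ell_{Z+1}\le 0.83\,p\quad\text{and}\quad \ell_1+p\ge\max\{0.9\,\ell(0.95),\ 0.95\,\ell(0.86),\ 0.98\,\ell(0.43)\}.$$
3. **Greedy.** Place the job on machine 1.

The algorithm clearly runs in polynomial time.

## 3. Setup for the proof

Suppose the algorithm fails. Consider the first job that creates a load above c·OPT, where OPT refers to the jobs up to and including that job. Scale so that OPT = 1.

A stack move creates a load of at most cΛ, and a lift creates a load of at most 1.83p. So the failing job is placed greedily, and ℓ₁ + p > c. Both summands are at most 1. Hence **the failing job is larger than h, and all loads already exceed h when it arrives.**

From now on, "move" and "state" refer only to the run before the failing job. Let L denote the current average load. In every state L ≤ Λ ≤ 1, and all loads are at most c. Each order statistic ℓᵢ is nondecreasing in time.

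A move *crosses* a level y if it takes a machine from load at most y to load above y. A machine is *short* if its load is at most h, and *tall* otherwise. The *mass* of a set of machines or jobs is its cardinality divided by m.

**Rounding convention.** In estimates of masses and averages we omit additive O(1/m) terms that come from rounding indices or replacing sums by integrals. These terms are uniform over inputs, because loads are bounded by c. Every contradiction below has a fixed positive margin, so it holds for all sufficiently large m.

The lift rule immediately gives the following fact.

> **(L)** If the machines with load above y have mass greater than 0.05, 0.14 or 0.57, then a lifted job satisfies ℓ₁ + p > 0.9y, 0.95y or 0.98y, respectively.

The next lemma explains the condition involving K·Aᵢ.

**Lemma 2.** *Suppose some stack move crosses y, and consider the last one. Call a machine with load at most y a y-machine.*

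*(a) Just after this move there are at least k y-machines, and the k most loaded of them have average load above y/K.*

*(b) Consider a later move that leaves at least n y-machines. It does not decrease the total load of the n most loaded y-machines, unless it is a lift that crosses y and leaves fewer than n+Z of them. In that case the decrease is at most ℓ_{Z+1} − ℓ₁.*

*Proof.* (a) The chosen machine i has ℓᵢ ≤ y < ℓᵢ + p ≤ K·Aᵢ, and the k machines just below it are y-machines.

(b) A move that does not cross y cannot decrease the total. A greedy crossing removes the least loaded y-machine. A crossing lift removes machine Z+1, which is among the top n only if fewer than n+Z remain afterwards. Its replacement among the top n has load at least ℓ₁. ∎

## 4. The growth inequalities

Put s = 0.575, so that s − κ = 0.23 and s + κ = 1 − z. Define the deficit, the excess and the top excess of a state by

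$$D=\int_0^1(h-\ell(r))^+dr,\qquad E=\int_0^1(\ell(r)-h)^+dr,\qquad Y=\int_{1-z}^1(\ell(r)-h)^+dr .$$

Then L = h − D + E. Any set of machines of mass at most z contributes at most Y to E.

We also need a weighted excess:

$$X=\int_0^1\omega(r)(\ell(r)-h)^+dr,\qquad 
\omega(r)=\begin{cases}1-e^{-c(r-s)}& s<r\le s+\kappa,\\ 1&\text{otherwise.}\end{cases}$$

We have Y ≤ X, and both are nondecreasing in time. With $\Omega(u)=\int_{1-u}^1\omega$,

$$X\ge\Omega(u)\,(\ell(1-u)-h). \tag{1}$$

Direct integration gives these lower bounds.

| u | 0.05 | 0.14 | 0.35 | 0.425 | 0.57 |
|---|---|---|---|---|---|
| Ω(u) ≥ | 0.05 | 0.107 | 0.167 | 0.1725 | 0.317 |

We also use h² − cκ/2 = 0.5068875, e^{−cκ} < 0.51651 and e^{−0.295c} < 0.56841.

Call a state *good* if it has at most k short machines and, in this state and all later ones:

- D ≤ 0.2, and
- the short machines of rank above 0.23, if there are any, have average load at least b.

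In particular, a state with at most k short machines and all loads above b is good.

**Lemma 3.** *Consider a good state in which the short machines have mass x.*

*(a) Every move from this state onward that crosses h satisfies p + ℓ(s) > cL.*

*(b) $h^2+c(X-D)\le e^{-cx}$.*

*(c) If exactly k machines are short and λ = min{Λ, 0.817}, then*

$$h^2+c(Y-D)+0.05c\,(c\lambda-h)\le e^{-0.295c}.$$

*Proof.* With at most k short machines, a move crossing h is not a stack move. Put S = ⌈sm⌉. Failure of the stack rule at S, together with goodness, gives

$$p+\ell_S>\min\{c\Lambda,KA_S\},\qquad KA_S\ge c\Big(1-\frac{(x'-0.23)^+}{2\kappa h}\Big)>0.817c, \tag{2}$$

where x′ is the short mass just before the move.

**A potential.** Fix n₁ ≤ k and put $w_n=(1+c/m)^{\min(n,n_1)}$. For a state with n ≤ k short machines, define

$$\Psi=w_nL-\frac1m\sum_{i=1}^n w_{n-i}\,\ell_{S+i-1}.$$

In the last state n = 0, so Ψ = L ≤ 1.

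A move that does not cross h raises the order statistics by nonnegative amounts that sum to p. Since $w_{n-i}\le w_n$, it does not decrease Ψ.

After any move the new loads satisfy ℓ′ᵢ ≤ ℓᵢ₊₁. So a move crossing h changes Ψ by at least

$$w_{n-1}\Big(L+\frac{p+\ell_S}{m}\Big)-w_nL=
\begin{cases} \frac{w_{n-1}}m\,(p+\ell_S-cL)& n\le n_1,\\[3pt] \frac{w_{n_1}}m\,(p+\ell_S)& n>n_1.\end{cases} \tag{3}$$

For parts (a) and (b) take n₁ = k. At short mass x′ we then have

$$\Psi=e^{cx'}\Big(L-\int_0^{x'}e^{-cj}\ell(s+j)\,dj\Big). \tag{4}$$

**Part (a).** Suppose some crossing move violates (a), and consider the state just before the last such move. By (2), cL > K·A_S, that is, L > A_S/h. Since L ≤ 1, one of the machines averaged in A_S is short. Thus θ := κ − x′ lies in [0, 0.115], and (2) gives

$$L\ge 0.8178+1.58\,\theta.$$

Put v = e^{−cx′}. By convexity, v ≤ 0.517 + 1.11θ.

Since D ≤ 0.2, we have E ≤ L − 0.715. So the machines of rank above s have average load at most

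$$U:=h+(L-0.715)/0.425.$$

The weight e^{−cj} decreases in j, while ℓ(s+j) increases. Hence the integral in (4) is at most (1−v)U/c, and

$$cv(\Psi-1)\ge F:=cL-U-v(c-U).$$

The expression F increases with L, because c > (1−v)/0.425. We may therefore evaluate it at L = 0.8178 + 1.58θ, where U ≤ 1.157 + 3.72θ < c. This gives

$$F\ge(1.566+3.02\theta)-(1.157+3.72\theta)-(0.517+1.11\theta)(0.758-3.72\theta)\ge0.017+0.38\theta .$$

So Ψ > 1.01. By (3), this move decreases Ψ by O(1/m), and no later move decreases it. This contradicts Ψ ≤ 1 in the last state.

**Part (b).** By (a) and (3), Ψ never decreases, so Ψ ≤ 1 in the given state. With v = e^{−cx}, equation (4) yields

$$h-D+X-h(1-v)/c\le v.$$

Multiply by c and use c − h = 1.

**Part (c).** Take n₁ = ⌈0.295m⌉ and v = e^{−0.295c}. The machines subtracted in Ψ have rank at most 1 − z and weight at most w_k. Therefore

$$v\Psi\ge h-D+Y-0.05h-h(1-v)/c.$$

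By (2) and (3), the next k − n₁ crossings raise vΨ by at least 0.05cλ in total. No other move decreases Ψ. Hence vΨ + 0.05cλ ≤ v, which rearranges to the claim. ∎

## 5. Failure requires a nearly flat base

Let t₀ be the first state with exactly k short machines.

**Lemma 4.** *No stack move crosses h.*

*Proof.* Suppose one does. By Lemma 2(a), the last such move precedes t₀. Consider any state from t₀ onward, with n short machines. By Lemma 2, the top n − Z of them, if any, have average load at least h/K > b. Since h − h/K = h/c,

$$D\le zh+(\kappa-z)h/c<0.1999.$$

So t₀ is good.

Now apply Lemma 2 with n = k up to t₀. At most Z lifts decrease the total. Each takes place when the tall mass is at least 1 − κ − z = 0.575. By (L), each decreases the total by at most

$$\ell_{Z+1}-\ell_1\le(\ell_{Z+1}+p-h)+0.02h.$$

The terms in parentheses are excesses on at most Z distinct machines. Thus, at t₀,

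$$D\le \kappa h/c+Y+0.02hz\le X+0.1664 .$$

It follows that h² + c(X − D) > 0.518 > e^{−cκ}, contradicting Lemma 3(b). ∎

**Lemma 5.** *At t₀ all loads exceed b.*

*Proof.* There are m jobs that cross h. Together with the failing job they cannot all exceed 1/2, because OPT = 1. So some job of size p ≤ 1/2 crosses h.

This job is not stacked, by Lemma 4. It is not lifted, because a lift creates a load of at most 1.83p ≤ h. So it is placed greedily, and ℓ₁ > h − 1/2 = b just before the move. It remains to show that this state precedes t₀.

Suppose it does not. Then it is good, with short mass x ≤ κ. Put d = ℓ(s) − h and u = h² − cx/2. Lemma 3(a) gives

$$\tfrac12+h+d>cL\ge c\,(h-x/2+0.425d),$$

so d > (u − 1/2)/0.1862. By (1), cX ≥ 0.1725·c·d ≥ 1.77(u − 1/2). Since D ≤ x/2, Lemma 3(b) now gives

$$u+1.77(u-\tfrac12)\le e^{-cx}.$$

The left side is affine in x. It exceeds 1 at x = 0 and exceeds 0.519 at x = κ. The right side is convex, so the inequality fails throughout [0, κ]. ∎

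**From now on X and Y denote their values at t₀.** Let Λ₀ be the value of Λ at t₀. Define, also at t₀,

$$W=\frac1m\sum_{i\le k}(\ell_i-b),\qquad \delta_0=\ell_1-b,\qquad \delta=\ell_{Z+1}-b .$$

Thus 0 < δ₀ ≤ δ. The state t₀ is good, and D = κ/2 − W there. Parts (b) and (c) of Lemma 3 give

$$W+X\le\varepsilon:=0.00505, \tag{5}$$

$$\Lambda_0\le0.814-10(W+Y). \tag{6}$$

For (6), part (c) first gives the bound for λ. The bound is below 0.817, so λ = Λ₀.

By (1), (5) and monotonicity, every state up to t₀ satisfies

$$\max\{0.9\,\ell(0.95),\ 0.95\,\ell(0.86),\ 0.98\,\ell(0.43)\}<h,\qquad \ell(0.65)\le h+0.0303 . \tag{7}$$

For a machine M, let π_M be the largest load it has while short, up to t₀. If M is tall at t₀, it crossed h by a greedy move or a lift, so π_M ≤ b + δ. If M is short at t₀, then π_M is its load at t₀. Consequently

$$W\ge z\delta_0+(\kappa-z)\delta+\frac1m\sum_M(\pi_M-b-\delta)^+ . \tag{8}$$

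In particular, δ ≤ ε/0.265 < 0.0191.

## 6. How the base was built

Put

$$\beta=b-\delta/0.83,\qquad\text{so that } 0.392<\beta<b .$$

Call a machine *low* if its load is at most β. Let τ be the first state with exactly Z low machines, and call these Z machines the *tail*. Let α be the minimum of 0.125 and the average load of the tail at τ.

After τ, a low machine can receive a job only by a greedy move. By Lemma 5, all tail machines have crossed β by t₀. The next two lemmas show that these crossings contribute substantially to W unless α is small.

**Lemma 6.** *A move that takes a tail machine across β does not cross h.*

*Proof.* Suppose it does. Then ℓ₁ + p > h, so the second condition of the lift rule holds by (7). Also p > h − β, so 0.83p > b + δ ≥ ℓ_{Z+1}.

The job was not lifted, so we must have p > 2ℓ_{Z+1} > 2β ≥ 0.83 − 2.41δ. But (6) and (8) give p ≤ Λ₀ ≤ 0.814 − 2.65δ, a contradiction. ∎

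**Lemma 7.** *Suppose a job of size p crosses β when n ≤ Z machines are low, and put x = n/m. Then*

$$p\ge P:=h\beta-cx(\beta-\alpha).$$

*Proof.* Assume p < P. The job was placed greedily, so it suffices to find a machine on which the stack rule applied.

Greedy crossings remove the least loaded low machine. Hence the remaining low machines have average load at least α. Put i = n + k + 1. The machines below position i contribute at least (κ+x)β − x(β−α) to L. Since c(1−κ−x) > 1 and ℓᵢ > β,

$$cL-\ell_i\ge c(\kappa+x)\beta-cx(\beta-\alpha)+\big(c(1-\kappa-x)-1\big)\beta=P .$$

So ℓᵢ + p ≤ cΛ. Also Aᵢ > β. The stack rule therefore applies at i unless

$$\ell_i>K\beta-P=(K-h)\beta+cx(\beta-\alpha). \tag{9}$$

Assume (9). Since β − α > 0.267, we obtain

$$\ell_i>h-0.454,\qquad \ell_i-b-\delta>0.0738+0.51x-2.42\delta>0 .$$

Let μ be the mass of short machines in positions i and above. By (5) and (8),

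$$\mu\le\frac{\varepsilon-0.265\,\delta}{0.0738+0.51x-2.42\,\delta}\le\frac{\varepsilon}{0.0738+0.51x}\le0.0685-0.3x .$$

The second inequality holds because 0.265·0.0738 > 2.42ε. The third follows from convexity by checking x = 0 and x = 0.08. So the tall mass is at least 0.655 − x − μ > 0.53.

Now consider the machine of rank 0.65. Its load is h + d, where 0 < d ≤ 0.0303 by (7). We have

$$L\ge(\kappa+x)\beta-x(\beta-\alpha)+(0.655-x)h-0.454\mu+0.35d ,$$

and hence

$$cL-(h+d)-P\ge c\big[(\kappa+x)\beta+(0.655-x)h-0.454(0.0685-0.3x)\big]-h-h\beta-0.33d .$$

The right side decreases in x. At x = 0.08 it is at least 0.0538 − 0.1012β − 0.33d > 0.001. Thus h + d + p ≤ cΛ.

The k machines just below this one all have load above β, and a mass of at least 0.18 of them is tall. So K times their average load is at least

$$K(0.18h+0.165\beta)/\kappa>1.39>h+d+P .$$

The stack rule applies at rank 0.65, a contradiction. ∎

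By Lemma 6, for a tail machine M the value π_M is at least its load at τ plus the size of the job that takes it across β. Summing Lemma 7 over n = 1, …, Z gives

$$\frac1m\sum_{M\in\text{tail}}(\pi_M-b-\delta)\ge z(\alpha+h\beta-b-\delta)-\frac{cz^2}{2}(\beta-\alpha).$$

Define

$$R=Y+\frac1m\sum_{M\notin\text{tail}}(\pi_M-b-\delta)^+\ge0 .$$

Substituting into (8), with β = b − δ/0.83, yields

$$W+Y\ge R+0.08\,\delta_0+0.104\,\delta+0.0861\,\alpha-0.00537 . \tag{10}$$

Since W + Y ≤ ε by (5),

$$\alpha\le0.1211-1.2\,\delta-11R . \tag{11}$$

In particular α < 0.125, so **α is the actual average load of the tail at τ**. Let a ≤ α be the minimum load at τ.

Now put

$$q_1=\tfrac12-\delta_0,\qquad q_2=0.95\beta-\alpha .$$

Then 1/4 < q₂ < q₁ < 1/2. By (10), (11) and δ₀ ≤ δ < 0.0191,

$$q_1+q_2+10(W+Y)\ge0.8405-0.139\,\alpha-0.105\,\delta-0.2\,\delta_0>0.817 .$$

Comparing this with (6), we obtain

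$$\Lambda_0<q_1+q_2=\min\{q_1+q_2,\ 3q_2\}. \tag{12}$$

We will contradict (12) by finding many jobs of sizes at least q₁ and q₂.

## 7. Counting large jobs

**Lemma 8.** *Every move before τ that crosses h is a lift. Apart from the first such moves, of mass 0.05, each creates a load above h + 0.138. The tall mass at τ is at most 0.087.*

*Proof.* Stack moves are excluded by Lemma 4. A greedy crossing would have p > h − α > q₁ + q₂, contrary to (12) and p ≤ Λ₀.

Once the tall mass exceeds 0.05, (L) and (11) show that a lifted job has p > 0.9h − α ≥ 0.7024. The lift creates a load of at least 1.5p > h + 0.138. These later lifts have mass below 0.037, since otherwise Y ≥ 0.037·0.138 > ε. ∎

**Lemma 9.** *No stack move crosses β.*

*Proof.* Suppose one does. After the last such move, take the first state with at most k + Z low machines. This state precedes τ. Let B be the set of the k most loaded low machines in it, and let ν_M be the load of M ∈ B in this state. By Lemma 2,

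$$\frac1m\sum_{M\in B}\nu_M\ge\kappa\beta/K . \tag{13}$$

From this state onward, the machines above β have mass at least 0.575. By (L), every subsequent lift has ℓ₁ + p > 0.98β. Put

$$\gamma=b+\delta-0.98\beta\le0.0083+2.181\,\delta<\beta-a .$$

Each M ∈ B either is in the tail or crosses β before τ. We bound ν_M − a in each case.

- *M is in the tail.* All tail loads at τ are at least a. So these machines together contribute at most z(α − a) to (1/m)Σ(ν_M − a).
- *M crosses β greedily.* Then ν_M − a ≤ 0.
- *M crosses β by a lift that does not cross h.* Then ν_M + p ≤ π_M and a + p > 0.98β. So ν_M − a ≤ γ + (π_M − b − δ)⁺.
- *M crosses both β and h by one of the first lifts in Lemma 8.* These machines have mass at most 0.05, and ν_M − a ≤ β − a.
- *M crosses both β and h by a later lift, reaching load h + o.* Then a + p > 0.9h and o > 0.138, so ν_M − a ≤ o + 0.1h ≤ 2o. These machines have mass below z, so (1/m)Σo ≤ Y.

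Adding these bounds and using (13) gives

$$\kappa\beta/K\le\kappa a+z(\alpha-a)+0.05(\beta-a)+0.295\gamma+2R .$$

The coefficient of a is positive, so we may replace a by α. As κ/K > 0.1648,

$$0.1148\,\beta\le0.295(\alpha+\gamma)+2R .$$

The left side is at least 0.0476 − 0.139δ. By (11), the right side is at most 0.0382 + 0.290δ. This forces δ > 0.021, contradicting δ < 0.0191. ∎

**Proof of Theorem 1.** By t₀, exactly j = m − k jobs have crossed h. By Lemma 4, each was lifted or placed greedily. A lifted one has size above h/1.83 = 1/2. A greedy one has size above h − (b + δ₀) = q₁. So all j jobs have size at least q₁.

By τ, jobs of mass 1 − z = 0.92 have crossed β. Discard the first ones, of mass 0.14. Also discard those that crossed h, which have mass at most 0.087 by Lemma 8. The remaining jobs have mass at least 0.693 > 2κ, so for large m there are at least 2k + 1 of them. They are distinct from the j jobs above.

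By Lemma 9, each remaining job was lifted or placed greedily. In both cases ℓ₁ + p > 0.95β, using (L) for the lifts. Since ℓ₁ ≤ α before τ, each has size at least q₂.

We have j + 2k + 1 = 2m + 1 − j. So at t₀,

$$p_{(j)}\ge q_1\qquad\text{and}\qquad p_{(2m+1-j)}\ge q_2 .$$

The definition of Λ now gives Λ₀ ≥ min{q₁ + q₂, 3q₂}, contradicting (12). Hence, for all sufficiently large m, the algorithm never creates a load above 1.915·OPT. ∎
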